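# Planar Maximum Flow and Upward Planarity of Triconnected Digraphs in Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic $O(n)$-time algorithm for maximum flow with arbitrarily many sources and sinks in $n$-vertex planar digraphs with bounded integer capacities. The previous bound was $O(n\log^3 n/\log^2\log n)$. As consequences, upward planarity of triconnected digraphs can be tested, and maximum matchings of planar bipartite graphs can be found, in $O(n)$ time.

## 1 Introduction

An *upward planar drawing* of a digraph is a drawing without crossings in which every edge climbs monotonically from its tail to its head. Such drawings are the standard way to display hierarchies, and deciding whether one exists is a basic problem in Graph Drawing.

The problem is NP-complete [13], so much work has gone into the running time of its tractable cases. Single-source digraphs can be tested in linear time [4]. Quadratic time suffices for outerplanar digraphs [21] and, as shown by Chaplick et al. [7], for directed partial 2-trees. In these two classes the difficulty lies in choosing the embedding. At the opposite extreme are the triconnected digraphs, for which Bertolazzi et al. [3] gave an $O(n^2)$-time test in 1994. Here only the outer face and the large angles have to be chosen. This is a flow problem in a planar network with small capacities and many sources and sinks.

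If the outer face is prescribed, all supplies and demands are known. The problem then reduces to shortest paths with negative lengths [20], which take $O(n\log n)$ time here [17]. Otherwise the demands are not known in advance, and one computes a *maximum* flow. Miller and Naor [20] left open how to exploit planarity for this problem in general. Borradaile et al. [5] solved it in $O(n\log^3 n)$ time, later reduced to $O(n\log^3 n/\log^2\log n)$ [15]. To our knowledge, no better bound has been published even for unit capacities, or for maximum matching in planar bipartite graphs. For unit capacities, linear time was known with one source and one sink [6, 9].

In this paper, we compute a maximum flow with any number of sources and sinks in a planar digraph in $O(n+C)$ time, where $C$ is the sum of the integer capacities (Theorem 3). This gives optimal algorithms for:

- testing upward planarity of triconnected digraphs and, more generally, finding all feasible outer faces of an embedded digraph (Theorem 4);
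- maximum matching in planar bipartite graphs (Corollary 1);
- testing rectilinear planarity of plane graphs (Corollary 2).

The algorithm has three ingredients.

First, we fix the outflows of the vertices greedily and never revise them. Borradaile et al. [5] also treat separator vertices one at a time and aim for a flow with no residual path from an excess to a deficit. We show that the greedy rule reaches such a flow in any vertex order. Hence no flow has to be routed until the end, and a processed region is summarized by the flows it admits across its boundary.

Second, we merge two summaries in time polynomially smaller than the square of their boundary size. A summary is a system of difference constraints, in the spirit of [20]; the polytopes that arise are essentially the polypositroids of [19]. Its matrix has the Monge property, as in [11], and few nonzero second differences. This kind of sparsity was developed in [25, 22, 14] and applied to planar distances in [1]. We show how to make a whole batch of greedy decisions on the sparse representation.

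Third, our summaries require regions with a *single* boundary curve, whereas standard planar decompositions produce regions with holes. We use bond carvings [23] instead. We prove that one can be found in linear time in which the $1.95$-th powers of the boundary sizes have a linear sum.

**Paper organization.** Section 2 contains preliminaries. Section 3 shows how to merge regions, and Section 4 how to choose them. Section 5 derives the flow algorithm, and Section 6 applies it to upward planarity. Section 7 lists open problems.

## 2 Preliminaries

All algorithms are deterministic and run on a RAM with words of logarithmic length. Graphs may have parallel edges but no loops; loops created by a contraction are deleted. A graph is *biconnected* if it is connected, has at least two vertices, and has no cut-vertex. A *block* is a maximal biconnected subgraph. We write $\delta(X)$ for the set of edges with exactly one end in $X$. Throughout, $p=1.95$.

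A *switch* of a digraph is a vertex with no incoming or no outgoing edges. An angle of a planar embedding is a *switch angle* if its two edges are both incoming or both outgoing. We denote by $2n_f$ the number of switch angles of a face $f$. The embedding is *bimodal* if the incoming edges are consecutive around every vertex.

**Theorem 1 ([3, 8]).** *A connected embedded digraph with at least one edge has an upward planar drawing with outer face $f_0$ if and only if it is acyclic and bimodal, and one angle can be selected at every switch so that $f_0$ contains $n_{f_0}+1$ selected angles and every other face $f$ contains $n_f-1$.*

A *network* is a graph in which every edge $e$ has a non-negative integer capacity in each direction. Let $c(e)$ be the sum of the two capacities. The *weight* of $e$ is
$$w(e)=\max\{1,\lceil\sqrt{c(e)}\,\rceil\}.$$
A *flow* $\varphi$ sends an integer net amount along each edge, within the capacities. Conservation is not required, and $\mathrm{out}_\varphi(v)$ is the net amount leaving $v$. A path is *residual* if one more unit can be sent along it.

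We use the standard decomposition of flows. If $\varphi$ and $\varphi'$ are flows, then $\varphi'-\varphi$ is a sum, without cancellation, of unit flows along cycles and paths that are residual for $\varphi$. Each path starts where $\mathrm{out}_{\varphi'}>\mathrm{out}_\varphi$ and ends where $\mathrm{out}_{\varphi'}<\mathrm{out}_\varphi$.

A *difference constraint* $h_j-h_i\le\lambda$, with $\lambda\in\mathbb Z$, is viewed as an arc from $i$ to $j$ of length $\lambda$. An equality counts as two constraints. The following is standard.

**Lemma 1.** *Consider a solvable, strongly connected system of difference constraints, with shortest-path distances $\mathrm{dist}$. An integer vector $h$ on a non-empty index set $J$ extends to an integer solution if and only if $h_t-h_s\le \mathrm{dist}(s,t)$ for all $s,t\in J$. In that case $h_x=\min_{s\in J}(h_s+\mathrm{dist}(s,x))$ is an extension. In particular, over the integer solutions, $h_j-h_i$ takes exactly the integer values in $[-\mathrm{dist}(j,i),\mathrm{dist}(i,j)]$.*

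A *bond carving* of a biconnected graph $G$ is a tree whose leaves are the vertices of $G$, whose internal nodes have degree three, and each of whose edges splits $V(G)$ into two sets that induce connected subgraphs. An internal node $\mu$ splits $V(G)$ into three sets. Its *load* $K(\mu)$ is the total weight of the edges between different sets.

**Theorem 2 ([16, 18]).** *There is an integer constant $\alpha\ge1$ such that, for every sufficiently large $r$, the edges of a connected simple planar graph with $N>r$ vertices can be partitioned in $O(N)$ time into at most $\alpha N/r$ pieces. Each piece has at most $\alpha r$ vertices, of which at most $\alpha\sqrt r$ are boundary vertices, that is, belong to another piece too.*

For $N\le r$ we use a single piece, which has no boundary vertices.

## 3 Merging Regions

Let $G$ be a biconnected plane network with at least three vertices and maximum degree at most three. Let $G'$ be obtained by subdividing every edge with a *midpoint*. Both halves inherit the capacities, and thus the weight, of the edge.

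Every vertex $v$ of $G'$ has an integer *target* $d(v)$, which is $0$ at midpoints. The *excess* of $v$ in a flow $\varphi$ is $d(v)-\mathrm{out}_\varphi(v)$. A flow is *stable* if no residual path leads from a vertex with positive excess to one with negative excess. In this section we compute a stable flow of $G'$ from a bond carving of $G$.

**The greedy rule.** We process the vertices of $G'$ one at a time. A flow is *consistent* if every processed vertex $v$ has the outflow $\beta(v)$ chosen for it. To process $z$, we let $\beta(z)$ be a value closest to $d(z)$ among the outflows of $z$ in consistent flows. A consistent flow therefore always exists.

**Lemma 2.** *Once all vertices have been processed, in any order, every consistent flow is stable.*

*Proof.* Suppose that a residual path leads from a vertex $z$ with positive excess to a vertex $z'$ with negative excess. Sending one unit along it brings the outflows of both vertices strictly closer to their targets and changes no other outflow. This contradicts the choice made for whichever of $z,z'$ was processed first. ∎

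**Regions and their matrices.** A *region* is a set $Z$ of processed vertices with no edge to any other processed vertex, together with a list $e_1,\dots,e_k$ of the edges of $\delta(Z)$, called *ports*. A *local flow* is a flow on the edges incident to $Z$ that has outflow $\beta(v)$ at each $v\in Z$. The constraints at the other processed vertices involve none of these edges. Hence the local flows are exactly the restrictions of the consistent flows.

A *profile* of $Z$ is an integer vector $(h_0,\dots,h_k)$ such that some local flow sends $h_a-h_{a-1}$ units out of $Z$ along $e_a$, for every $a$. The *matrix* of $Z$ is
$$M(i,j)=\max\{h_j-h_i : h\text{ is a profile of }Z\}.$$
It has zero diagonal and satisfies the triangle inequality. The region is *exact* if every integer vector satisfying all the constraints $h_j-h_i\le M(i,j)$ is a profile.

Every profile has $h_k-h_0=\beta(Z):=\sum_{v\in Z}\beta(v)$. For $k>0$, we extend profiles to all integer indices by $h_{i+k}=h_i+\beta(Z)$. Then
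$$M(i,j+k)=M(i-k,j)=M(i,j)+\beta(Z).\tag{1}$$

**Lemma 3.** *If $i\le i'\le j\le j'\le i+k$, then $M(i,j)+M(i',j')\ge M(i,j')+M(i',j)$.*

*Proof.* Give each port its own copy of its end outside $Z$. Let $A$ consist of the ports $i'+1,\dots,j$ and $B$ of the ports $i+1,\dots,j'$, modulo $k$. Note that $A\subseteq B$. Take a local flow that maximizes the amount leaving through $A$ and, subject to this, the amount leaving through $B$.

Suppose that another local flow sends more through $B$. Decomposing the difference gives a residual path from the outer end of a port not in $B$ to the outer end of a port in $B$. Augmenting along it increases the amount through $B$ and does not decrease the amount through $A$, a contradiction.

Hence one profile $h$ attains both $M(i',j)$ and $M(i,j')$. Their sum is $(h_j-h_i)+(h_{j'}-h_{i'})\le M(i,j)+M(i',j')$. ∎

From now on, $K$ is an upper bound on the total weight of the ports, so $k\le K$. The notation $\tilde O$ hides factors polylogarithmic in $K$ only. Define
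$$\gamma(a,b)=M(a-1,b-1)+M(a,b)-M(a-1,b)-M(a,b-1).$$
By (1), $\gamma$ has period $k$ in both arguments, and we regard it as a $k\times k$ matrix. A *table* for $Z$ stores the nonzero entries of $\gamma$ and returns any entry of $M$ in $O(\log^2K)$ time. As in [22], we find the nonzero entries by binary search.

**Lemma 4.** *Row $a$ and column $a$ of $\gamma$ each contain at most $c(e_a)$ nonzero entries off the diagonal. If the entries of $M$ can be evaluated in $\tilde O(1)$ time, then a table can be built in $\tilde O(K^{4/3})$ time.*

*Proof.* Lemma 3 with indices $a-1,a,b-1,b$ gives $\gamma(a,b)\ge0$ for $a<b<a+k$. On the diagonal,
$$\gamma(a,a)=-M(a-1,a)-M(a,a-1)\ge-c(e_a).$$
Every row and column of $\gamma$ sums to zero, by telescoping and (1). Since the entries are integers, the first claim follows.

The ports of weight at most $K^{1/3}$ satisfy $\sum c(e_a)\le\sum w(e_a)^2\le K^{4/3}$. There are at most $K^{2/3}$ other ports, and hence at most $K^{4/3}$ pairs of them. So $\gamma$ has $O(K^{4/3})$ nonzero entries.

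For fixed $a$, the sum $\gamma(a,a+1)+\dots+\gamma(a,b)$ is non-decreasing for $a\le b<a+k$, and it telescopes to four entries of $M$. Binary search thus finds each nonzero entry in $\tilde O(1)$ time. Finally, for $0\le i,j\le k$,
$$M(i,j)=M(i,0)+M(0,j)+\sum_{1\le a\le i,\ 1\le b\le j}\gamma(a,b).$$
We store row $0$ and column $0$ of $M$, and a range tree on the nonzero entries of $\gamma$. ∎

We use three operations on exact regions. After each one we build a fresh table, so the logarithmic factors do not accumulate.

**Rotation and union.** Rotating the list of ports cyclically shifts the window of indices. By (1), this preserves exactness.

Let $Z_1,Z_2$ be disjoint exact regions with $k_1$ and $k_2$ ports, and give $Z_1\cup Z_2$ the concatenation of their lists. Their local flows are independent. Hence a vector is a profile of the union if and only if its parts on $0,\dots,k_1$ and on $k_1,\dots,k_1+k_2$ are profiles of $Z_1$ and $Z_2$. The union is therefore exact. Its matrix agrees with the given ones on the two parts, and $M(i,j)=M(i,k_1)+M(k_1,j)$ for indices in different parts.

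By Lemma 4, both operations take $\tilde O(K^{4/3})$ time.

**Zipping.** The third operation processes a batch of midpoints.

**Lemma 5.** *Let $Z$ be an exact region with a table. Suppose that, for $j=1,\dots,\ell$, the ports $e_{\ell+1-j}$ and $e_{\ell+j}$ are the two edges at a midpoint $z_j$. Let $\omega$ be the total weight of these $2\ell$ ports. In time*
$$\tilde O\big(\ell^3+\ell\omega\sqrt K+K^{4/3}\big)$$
*we can process $z_1,\dots,z_\ell$ and build a table for the region $Z'=Z\cup\{z_1,\dots,z_\ell\}$ with ports $e_{2\ell+1},\dots,e_k$. This region is exact. Within the same time, any profile of $Z'$ can later be extended to a profile of $Z$ that gives every $z_j$ the outflow $\beta(z_j)$.*

*Proof.* Let $I=\{0,\dots,2\ell\}$ and $J=\{2\ell,\dots,k\}$. We index the profiles of $Z'$ by $J$. If $k=2\ell$, such a profile is an arbitrary single integer and no table is needed.

*The greedy choices.* Put $o_j=h_{\ell+j}-h_{\ell-j}$, so that $o_0=0$. The outflow of $z_j$ equals $o_{j-1}-o_j$. Processing $z_j$ therefore means adding an equality that fixes $o_j$ to the feasible value closest to the already fixed $o_{j-1}$.

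Since $Z$ is exact, we may start from the system of constraints given by $M$. All new arcs have both ends in $I$, and $M$ satisfies the triangle inequality. So distances between indices of $I$ are attained by paths inside $I$. We keep these distances explicitly. By Lemma 1, they give the feasible interval for $o_j$. After an equality is added, they can be updated in $O(\ell^2)$ time, because a simple path uses at most one of the two new arcs. This takes $\tilde O(\ell^3)$ time in total.

Let $\mathrm{dist}$ refer to the final system. The profiles of $Z'$ are the restrictions to $J$ of its integer solutions. By Lemma 1, $Z'$ is exact and its matrix $M'$ is the restriction of $\mathrm{dist}$ to $J$. Split a shortest path at its first or last index in $I$. For $s,t\in J$ and $y\in I$, this gives
$$\mathrm{dist}(s,y)=\min_{x\in I}\big(M(s,x)+\mathrm{dist}(x,y)\big),\tag{2}$$
$$M'(s,t)=\min\{M(s,t),Q(s,t)\},\quad\text{where}\quad Q(s,t)=\min_{y\in I}\big(\mathrm{dist}(s,y)+M(y,t)\big).\tag{3}$$
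By Lemma 4, it remains to evaluate $Q$ in $\tilde O(1)$ time.

*Lower envelopes.* Let $g_0,\dots,g_{2\ell}$ be functions on $J$, each evaluable in $\tilde O(1)$ time, such that $g_{x'}-g_x$ is non-decreasing whenever $x<x'$. Then $g_{x'}-\min_{x<x'}g_x$ is non-decreasing. Hence $g_{x'}$ improves on its predecessors on a prefix of $J$, which binary search finds. Inserting the functions in order, we split $J$ in $\tilde O(\ell)$ time into $O(\ell)$ intervals, each with a known minimizer. Afterwards $\min_x g_x$ can be evaluated in $\tilde O(1)$ time.

Take $x<x'$ in $I$ and $s<s'$ in $J$. Apply Lemma 3 to the indices $x,x',s,s'$ and to the indices $s,s',x+k,x'+k$. It follows that both
$$M(x',\cdot)-M(x,\cdot)\qquad\text{and}\qquad M(\cdot,x')-M(\cdot,x)$$
are non-decreasing on $J$. The envelope construction thus applies to (2) for fixed $y$, and to $Q(s,\cdot)$ for fixed $s$. We build the envelope (2) for every $y\in I$, in $\tilde O(\ell^2)$ time. Now $\mathrm{dist}(s,y)$ can be evaluated in $\tilde O(1)$ time.

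*Leaders.* We cannot afford an envelope for every row of $Q$. Call $s\in J$ a *leader* if $s=2\ell$ or if $\gamma(s,b)\ne0$ for some $b\in\{1,\dots,2\ell\}$. The leaders can be read off the table. By Lemma 4, their number is at most
$$1+\sum_{b=1}^{2\ell}\min\{k,c(e_b)\}\le 1+\sum_{b=1}^{2\ell}\sqrt{k\,c(e_b)}\le1+\omega\sqrt K.$$
If $s$ is not a leader, then $M(s,x)-M(s-1,x)$ is the same for all $x\in I$. Let $s^*$ denote the largest leader not exceeding $s$. Then
$$M(s,x)=M(s^*,x)+M(s,0)-M(s^*,0)\qquad\text{for all }x\in I.\tag{4}$$
By (2) and (3), $Q(s,t)=Q(s^*,t)+M(s,0)-M(s^*,0)$. It therefore suffices to build the envelopes $Q(s^*,\cdot)$ for the leaders, which takes $\tilde O(\ell\omega\sqrt K)$ time.

*Extending a profile.* Let $h$ be a profile of $Z'$. For each $x\in I$ we compute $m_x=\min_{s\in J}(h_s+M(s,x))$. By (4), among the indices $s$ with the same leader we need only one that minimizes $h_s+M(s,0)$. So this takes $\tilde O(K+\ell\omega\sqrt K)$ time. By Lemma 1 and (2), the values $h_y=\min_{x\in I}(m_x+\mathrm{dist}(x,y))$, for $y\in I$, extend $h$ to a solution of the final system. ∎

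**Traversing the carving.** We now combine the three operations.

**Lemma 6.** *Given a bond carving of $G$, a stable flow of $G'$ can be computed in $O(\sum_\mu K(\mu)^p)$ time, where $\mu$ ranges over the internal nodes.*

*Proof.* We first process all vertices of $G$, which are pairwise non-adjacent in $G'$. Each becomes a region with at most three ports. Its profiles are described by the capacities and by $h_k-h_0=\beta(v)$. These are difference constraints, so the region is exact. It is handled in constant time.

Root the carving at a leaf $v_0$ and traverse it bottom-up. For the set $X$ of leaves below a node, we construct an exact region consisting of $X$ and the midpoints of the edges inside $X$. We also maintain the plane graph in which every finished set is contracted to a vertex. The ports of the region of $X$ are listed in clockwise order around that vertex.

Let $\mu$ be a node whose children have leaf sets $X$ and $Y$. The set $X\cup Y$ is connected, so the two contracted vertices are joined by $q\ge1$ parallel edges. These edges cut the sphere into $q$ faces. The rest of the graph is connected, and hence lies in a single one of them. So the $q$ edges are consecutive around both vertices, in opposite orders.

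We rotate the lists so that the list of $X$ ends with halves of these edges, in the order $f_q,\dots,f_1$, and the list of $Y$ starts with their other halves, in the order $f_1,\dots,f_q$. The ports of the union have total weight at most $K=2K(\mu)$. We process the midpoints of $f_1,\dots,f_q$ in batches of $\ell=\lceil K^{5/12}\rceil$, the last batch possibly shorter. Each batch takes one rotation and one application of Lemma 5. The surviving ports are in clockwise order around the contraction of $X\cup Y$.

There are $O(K^{7/12})$ batches, and their weights $\omega$ sum to at most $K$. The time spent at $\mu$ is thus
$$\tilde O\big(K^{7/12}(K^{5/4}+K^{4/3})+K^{5/12}K^{3/2}\big)=\tilde O(K^{23/12})\subseteq O(K^p).$$
At the end we merge $V(G)\setminus\{v_0\}$ with $\{v_0\}$ in the same way, and charge the cost to the neighbor of $v_0$ in the carving. Now all vertices are processed and no ports remain.

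We keep all tables and undo the operations in reverse order, starting from the profile $(0)$. A zip is undone by the extension in Lemma 5, a union by splitting the profile, and a rotation by shifting indices. None of these steps changes the amount already assigned to a port. We obtain a profile for every vertex of $G$, and thus a flow on every edge of $G'$, with outflow $\beta$ everywhere. By Lemma 2, this flow is stable. ∎

## 4 Choosing the Regions

In this section we construct a bond carving with small loads. It need not be balanced.

Let $\deg_w(v)$ be the total weight of the edges at $v$. The *volume* of a vertex set $U$ is $\sum_{v\in U}\deg_w(v)$. A *clustering* $\mathcal U$ of a graph $H$ is a partition of its vertices into connected sets. We denote by $H/\mathcal U$ the graph obtained by contracting every cluster, keeping parallel edges.

**Lemma 7.** *Let $\mathcal U$ be a clustering of a connected graph $H$ in which every non-singleton cluster has volume at most $L$. Bond carvings of all blocks of $H/\mathcal U$ can be turned into bond carvings of all blocks of $H$ in $O(|E(H)|)$ time. The existing loads do not change, and at most $|V(H)|$ internal nodes are added, each of load at most $L$.*

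*Proof.* A cluster meets a block of $H$ in a connected or empty set. Moreover, the blocks of $H/\mathcal U$ are obtained by contracting each block of $H$ separately and taking the blocks of the results. We can thus treat each block $B$ of $H$ separately. A carving of $B$ has $|V(B)|-2$ internal nodes, and these numbers sum to at most $|V(H)|$. So assume that $H$ is biconnected.

Suppose that $V(H)$ is partitioned into two connected sets $X,Y$. Then $H/X$ and $H/Y$ are biconnected, and we say that $H$ *splits* into these graphs. Bond carvings of the two graphs give one of $H$: delete the leaves $X$ and $Y$ and join their neighbors. This preserves all loads.

For a non-singleton cluster $U$, let $H_U$ be obtained from $H$ by contracting each component of $H-U$. Each such component has a connected complement, so we can split along these components one after another. This yields $H_U$ and, for each component $Y$, the subgraph of $H/U$ induced by $Y$ and the vertex $U$.

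Every other cluster $U'$ lies in one of these subgraphs. That subgraph arises from $H$ by contracting a connected set disjoint from $U'$, so it defines the same graph $H_{U'}$. We continue with all clusters. Besides the graphs $H_U$, this leaves biconnected subgraphs of $H/\mathcal U$ that were separated only at cut-vertices. They are the blocks of $H/\mathcal U$.

Two edges of $\delta(U)$ lead to the same component of $H-U$ if and only if they lie in the same block of $H/\mathcal U$. Hence all the graphs $H_U$ can be built in linear total time.

An $st$-numbering [10] orders the vertices of the biconnected graph $H_U$, in linear time, so that every prefix and every suffix is connected. The caterpillar with its leaves in this order is a bond carving of $H_U$. Every edge of $H_U$ has an end in $U$, so all its loads are at most $L$. Joining the carvings along the splits completes the proof. ∎

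**Lemma 8.** *Let $G$ be a biconnected planar graph with maximum degree at most three and positive integer edge weights, and let $W=\sum_e w(e)^p$. A bond carving of $G$ with $\sum_\mu K(\mu)^p=O(W)$ can be computed in $O(W)$ time.*

*Proof.* We contract $G$ to a single vertex by a sequence of clusterings, and then apply Lemma 7 in reverse order. Fix a perfect square $r$, large enough for Theorem 2, such that
$$3\alpha(6\alpha)^p\,r^{p/2-1}\le\tfrac12.\tag{5}$$
This is possible because $p<2$. Let $D_i=(6\alpha\sqrt r)^i$.

Round $i=0,1,\dots$ starts with a connected planar graph $H_i$ on $N_i\ge2$ vertices, where $H_0=G$. A vertex is *heavy* in this round if its weighted degree in $H_i$ exceeds $D_i$. Let $\eta_i$ be the number of heavy vertices. We maintain the invariant that heavy vertices are uncontracted vertices of $G$, and thus have at most three edges.

Put $\Delta=\alpha\sqrt r\,D_i$. The round performs three contractions, in which the heavy vertices remain singletons.

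*Step 1: reducing the total weight.* Apply Theorem 2 to the simple graph underlying $H_i$, and assign each vertex to one piece containing it. Let $V_P$ be the set assigned to the piece $P$. Call $P$ *spoiled* if it contains a heavy vertex. There are at most $3\eta_i$ spoiled pieces.

For every unspoiled piece $P$, we contract the components of $H_i[V_P]$. Their volumes are at most $\alpha rD_i$. Consider an edge $uv$ with $u\in V_P$ and $v\notin V_P$. If it belongs to $P$, then $v$ is a boundary vertex of $P$; otherwise $u$ is. Hence $\delta(V_P)$ has weight at most $\Delta$.

After this step, every non-heavy vertex has weighted degree at most $\Delta$. The spoiled pieces contribute at most $3\eta_i\alpha rD_i$ to the sum of these degrees. So the sum is at most $q\Delta$, where
$$q=\alpha N_i/r+3\sqrt r\,\eta_i.$$

*Step 2: joining small neighbors.* Start from singleton clusters and scan the edges between non-heavy vertices. Whenever an edge joins two distinct clusters that each have volume at most $\Delta$, unite them. Then contract the clusters.

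Call a resulting non-heavy vertex *big* if its cluster had volume greater than $\Delta$, and *small* otherwise. All these volumes are at most $2\Delta$, and there are at most $q$ big vertices. No two small vertices are adjacent, because volumes only grow during the scan.

*Step 3: absorbing small vertices.* Consider each small vertex that has one or two distinct neighbors, all of them big. Join it to a neighbor with which it shares at least half of its weighted degree. The cluster of a big vertex $v$ then has volume at most $3\deg_w(v)\le6\Delta=D_{i+1}$. We contract these clusters. If more than one vertex remains, the result is $H_{i+1}$, and the invariant holds for it.

*Analysis.* A small vertex that survives in $H_{i+1}$ has a heavy neighbor or at least three big neighbors. There are at most $3\eta_i$ of the first kind. If there are $s$ of the second kind, the edge bound for simple planar bipartite graphs gives $3s\le2(s+q)$, so $s\le2q$. Therefore
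$$N_{i+1}\le3q+4\eta_i=3\alpha N_i/r+O(\eta_i).$$
By (5), the quantities $\Phi_i=N_iD_i^p$ satisfy $\Phi_{i+1}\le\Phi_i/2+O(\eta_iD_i^p)$.

The thresholds $D_i$ grow geometrically, and $G$ has maximum degree at most three. By the invariant,
$$\sum_i\eta_iD_i^p\le\sum_{v\in V(G)}\ \sum_{i:\,D_i<\deg_w(v)}D_i^p=O\Big(\sum_{v\in V(G)}\deg_w(v)^p\Big)=O(W).$$
Since $\Phi_0=|V(G)|=O(W)$, we get $\sum_i\Phi_i=O(W)$. In particular, the process terminates.

By Lemma 7, round $i$ contributes at most $3N_i$ internal nodes, each of load $O(D_i)$. The graph $H_i$ has $O(N_iD_i)$ edges, and each union in Step 2 relabels $O(D_i)$ vertices. So the round takes $O(N_iD_i)$ time. Both its running time and its contribution to $\sum_\mu K(\mu)^p$ are thus $O(\Phi_i)$. ∎

## 5 Maximum Flows

We now remove the restrictions on degree and connectivity, and turn a stable flow into a maximum one. For disjoint vertex sets $S$ and $T$, an *$S$–$T$ flow* has zero outflow outside $S\cup T$. Its *value* is the total outflow of $S$.

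**Theorem 3.** *Let $G_0$ be an $n$-vertex planar digraph whose arcs have positive integer capacities with sum $C$, and let $S,T$ be disjoint sets of vertices. A maximum $S$–$T$ flow and a minimum $S$–$T$ cut can be computed in $O(n+C)$ time.*

*Proof.* Assume $n\ge3$. Replace each arc by parallel *unit edges*, with capacity $1$ forward and $0$ backward. Embed the graph, and make it biconnected by adding edges of capacity $0$ that triangulate the underlying simple graph. There are now $m=O(n+C)$ edges.

*Reducing the degrees.* For each vertex $v$, of degree $g$, take a balanced binary tree whose $g$ leaves are the edge-ends at $v$ in clockwise order. Replace $v$ by the internal nodes of this tree, and let the root take the name $v$. The *tree edge* above an internal node with $j$ descendant leaves gets capacity $j$ in both directions.

The resulting plane network $G$ has maximum degree at most three. It is biconnected, since splitting a vertex into two adjacent vertices that each keep an old edge preserves biconnectivity. The tree edges of $v$ contribute
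$$O\Big(\sum_{i\ge0}(g/2^i)\,2^{ip/2}\Big)=O(g)$$
to $W=\sum_e w(e)^p$. Hence $W=O(m)$.

Every $S$–$T$ flow of $G_0$ extends to one of the same value in $G$, and thus in $G'$: each tree edge carries the net amount of the leaves below it.

*Finding a saturated cut.* Set $d=m+1$ on $S$, $d=-m-1$ on $T$, and $d=0$ elsewhere. By Lemmas 8 and 6, we obtain a stable flow $\varphi$ of $G'$ in $O(m)$ time. The outflow of a root is at most $g\le m$ in absolute value. So all vertices of $S$ have positive excess, and all vertices of $T$ have negative excess.

Let $A$ be the set of vertices reachable by residual paths from vertices with positive excess. It contains every vertex with positive excess and, by stability, none with negative excess. Therefore:

- $S\subseteq A$, and the vertices of $A\setminus S$ have outflow at most $0$;
- $T\cap A=\emptyset$, and the vertices outside $A\cup T$ have outflow at least $0$;
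- every edge of $\delta(A)$ is saturated in the direction leaving $A$, so no flow enters $A$.

Let $F$ be the total capacity leaving $A$. No $S$–$T$ flow of $G_0$ has value greater than $F$. Also,
$$F=\sum_{v\in A}\mathrm{out}_\varphi(v)\le\sum_{v\in S}\mathrm{out}_\varphi(v)\le2m.$$

*Extracting the flow.* Contract all halves of tree edges that are not in $\delta(A)$. The absolute amounts on the remaining edges sum to at most $2m+F=O(m)$. We can thus decompose the flow into unit paths and cycles in $O(m)$ time.

Since no flow enters $A$, exactly $F$ of the paths leave $A$. Each of these starts at a vertex with positive outflow inside $A$, which must contain a vertex of $S$. Likewise, it ends at a vertex that contains a vertex of $T$. Contracting the trees completely turns these paths into $F$ walks from $S$ to $T$ in $G_0$. Together they use each unit edge at most once, and only forward. They form a flow of value $F$, which is therefore maximum. A search in its residual graph gives a minimum cut. ∎

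**Corollary 1.** *Let a planar bipartite graph with $n$ vertices and $m$ edges be given, with a non-negative integer bound $u(v)$ at every vertex. A largest set of edges containing at most $u(v)$ edges at each vertex $v$ can be found in $O(n+m)$ time. In particular, a maximum matching of a simple planar bipartite graph can be found in $O(n)$ time.*

*Proof.* Direct all edges from the first class to the second, with capacity $1$. Attach a private source to each vertex $v$ of the first class and a private sink to each vertex $v$ of the second, by an arc of capacity $\min\{u(v),\deg(v)\}$. Omit arcs of capacity $0$. This digraph is planar and has $C\le3m$, so Theorem 3 applies. ∎

## 6 Upward Planarity with No Prescribed Outer Face

As in [3], we compute one maximum assignment of angles and then look for two augmenting paths to each candidate outer face. A dominator tree lets us treat all candidates at once.

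**Theorem 4.** *Let $G$ be a connected simple $n$-vertex digraph embedded on the sphere. In $O(n)$ time one can list all faces that are the outer face of some upward planar drawing respecting the embedding. In particular, upward planarity of triconnected digraphs can be tested in $O(n)$ time.*

*Proof.* Assume $n\ge2$. If $G$ is not acyclic or not bimodal, the list is empty. Otherwise $n_f\ge1$ for every face $f$.

Let $G$ have $m$ edges and $\sigma$ switches. Each non-switch vertex has exactly two angles that are not switch angles, so $\sum_f n_f=m-n+\sigma$. By Euler's formula,
$$\sum_f(n_f-1)=\sigma-2.$$

Consider the planar bipartite graph on the switches and the faces that has one edge for each angle at a switch. Apply Corollary 1 with bound $1$ at the switches and bound $n_f-1$ at each face $f$. A selection as in Theorem 1 would give a solution of size $\sigma-2$, by dropping two angles of $f_0$. So if fewer than $\sigma-2$ edges are selected, the list is empty. Otherwise every face meets its bound, and exactly two switches $u_1,u_2$ have no selected angle.

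Direct the selected edges from faces to switches, and the other edges from switches to faces. We claim that a face $f_0$ satisfies Theorem 1 if and only if there are arc-disjoint paths to $f_0$ from $u_1$ and from $u_2$.

Given such paths, exchanging selected and unselected edges along them yields the required selection. Conversely, take a selection for $f_0$ and form its symmetric difference with ours. In this subgraph, out-degree minus in-degree is $1$ at $u_1$ and $u_2$, is $-2$ at $f_0$, and is $0$ elsewhere. It therefore contains the two paths.

Add a root $\rho$ with one arc to each of $u_1,u_2$, and subdivide every arc. By Menger's theorem, the two paths exist if and only if $f_0$ is reachable from $\rho$ and no subdivision vertex lies on all paths from $\rho$ to $f_0$. The second condition says that no ancestor of $f_0$ in the dominator tree is a subdivision vertex. This tree can be computed in linear time [2], and one traversal of it decides the condition for all faces.

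Finally, a triconnected planar graph has a unique embedding on the sphere up to reflection, and it can be found in linear time. Reflection preserves upward planarity, so it suffices to test this embedding. ∎

The flow algorithm also applies to *rectilinear* drawings, in which every edge is a single horizontal or vertical segment.

**Corollary 2.** *Whether a connected $n$-vertex plane graph has a planar rectilinear drawing with the given embedding and outer face can be tested in $O(n)$ time.*

*Proof.* Assume $n\ge2$, and let $|f|$ be the number of angles of a face $f$. By [24], a drawing exists if and only if the angles can be given values in $\{1,2,3,4\}$ that sum to $4$ at each vertex, to $2|f|-4$ in each internal face, and to $2|f|+4$ in the outer face.

Subtract $1$ from every value, and represent each angle by three parallel edges between its vertex and its face. The task becomes finding a subgraph with prescribed degrees in a planar bipartite graph. We reject if a prescribed degree is negative, and otherwise apply Corollary 1. ∎

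## 7 Concluding Remarks

We have shown that planar maximum flow with bounded integer capacities and any number of sources and sinks takes linear time. The same holds for upward planarity testing once the embedding on the sphere is known.

Our method does not choose among embeddings, so it does not answer the question of [7] on partial 2-trees. A linear-time test for that class would also solve Partition in time linear in the sum of the input numbers [12].

Two further questions remain. Can the linear bound be extended to large capacities, for which the matrix $\gamma$ need not be sparse? Can it be extended to minimum-cost flows with small costs, and so to bend-minimum orthogonal drawings of plane graphs?
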